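\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{nota}{Notation}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\RM}{\operatorname{RM}}
\newcommand{\Up}{U_2^{\perp}}

\title{Fields and translations in ranked groups with involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every infinite simple group of finite Morley rank containing an involution has a non-nilpotent Borel subgroup, and therefore interprets an algebraically closed field. This proves a conjecture of Deloro and Wiscons. We also prove a conjecture of Borovik and Burdges, in a stronger form: in a connected group of odd type, every non-central involution $i$ has a conjugate $j$ such that $ij$ centralises no maximal $2$-torus. Both proofs locate a quasi-Frobenius section of the group and study the products of two involutions in it. No inductive hypothesis on simple sections is made.

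\begin{center}\textbf{Résumé}\end{center}
Tout groupe simple infini de rang de Morley fini contenant une involution possède un sous-groupe de Borel non nilpotent, et interprète donc un corps algébriquement clos. Ceci démontre une conjecture de Deloro et Wiscons. Nous démontrons aussi une forme forte d'une conjecture de Borovik et Burdges : dans un groupe connexe de type impair, toute involution non centrale $i$ a une conjuguée $j$ telle que $ij$ ne centralise aucun $2$-tore maximal.
\end{abstract}

\section{Introduction}

A simple algebraic group over an algebraically closed field is a ranked group, that is, a group of finite Morley rank. The Cherlin--Zilber conjecture asserts that there are no other infinite simple ranked groups. The first thing it predicts is that such a group interprets a field. In an algebraic group the field is found inside a Borel subgroup, where a torus acts on a root group. By a theorem of Zilber, the same construction works in any ranked group with a non-nilpotent \emph{Borel subgroup} (maximal definable connected solvable subgroup). The difficulty is to produce one.

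Real Lie groups show what has to be excluded. In $\mathrm{SO}_3(\mathbb{R})$, the connected solvable subgroups are abelian and every element commutes with a circle. In $\mathrm{PGL}_2(\mathbb{C})$ both properties fail because of the unipotent elements, and these are products of two involutions. One therefore expects the involutions of a ranked group to force the existence of elements that behave like unipotent ones.

We use the following terminology. A ranked group is $\Up$ if it has no infinite elementary abelian $2$-subgroup. A connected $\Up$ group with involutions is of \emph{odd type}. A \emph{$2$-torus} is a divisible abelian $2$-group.

\begin{definition}
A \emph{translation} is a product of two involutions. An element of a ranked $\Up$ group $G$ is \emph{elliptic} in $G$ if it centralises a maximal $2$-torus of $G$.
\end{definition}

\begin{definition}[\cite{DW,Zam}]
A subgroup $C$ of $G$ is \emph{TI} if distinct conjugates of $C$ meet trivially. The pair $C<G$ is \emph{quasi-Frobenius} if $C$ is proper, TI, and of finite index in $N_G(C)$.
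\end{definition}

The expectation above has been formulated in two conjectures.

\begin{conjecture}[Deloro--Wiscons {\cite[\S1.2]{DW}}]\label{conj:DW}
An infinite simple ranked group whose Borel subgroups are all nilpotent has no involutions.
\end{conjecture}

\begin{conjecture}[Borovik--Burdges {\cite[Conjecture 1]{BB}}]\label{conj:BB}
Let $G$ be an infinite simple ranked group with involutions, and let $T$ be the connected component of a Sylow $2$-subgroup. Then some translation lies in no conjugate of $C_G(T)^{\circ}$.
\end{conjecture}

The first question goes back to the study of bad groups. Nesin \cite{Nes} settled it in rank $3$. Corredor \cite{Cor}, and independently Borovik and Poizat, settled it when all proper definable connected subgroups are nilpotent (see \cite[Chapter 13]{BN}). Borovik and Burdges \cite{BB}, in the absence of unipotent torsion, and then Deloro and Wiscons \cite[Theorem B]{DW}, proved it assuming that Borel subgroups are conjugate inside every definable connected subgroup. The second conjecture is known when $C_G(T)$ is TI, by \cite[Theorem A]{DW}. To our knowledge these were the strongest results available. We prove both conjectures.

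After some preliminaries (\S2), we construct a field (\S3).

\begin{theorem}\label{thm:field}
Let $G$ be a connected ranked $\Up$ group with a non-central $2$-element. Then there are a definable algebraically closed field $K$, a definable subgroup $U\leq G$ definably isomorphic to $K^{+}$, and a definable connected nilpotent subgroup $S\leq N_G(U)$ which acts on $U$ as an infinite group of scalars. In particular, $G$ has a non-nilpotent Borel subgroup.
\end{theorem}

\begin{theorem}\label{thm:nilpotent}
Let $G$ be a connected ranked group whose Borel subgroups are nilpotent, and let $F(G)$ be its Fitting subgroup. Then $G/F(G)^{\circ}$ has no involutions. In particular, Conjecture \ref{conj:DW} holds, and every infinite simple ranked group with an involution interprets an algebraically closed field.
\end{theorem}

We then turn to elliptic translations (\S4).

\begin{theorem}\label{thm:elliptic}
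Let $G$ be a connected ranked $\Up$ group and let $i$ be a non-central involution. Then $i$ has a conjugate $j$ such that $ij$ is not elliptic.
\end{theorem}

Conjecture \ref{conj:BB} follows. So does the fact that the conjugates of the centraliser of a maximal $2$-torus cover $G$ only when that torus is central.

The idea we start from is due to Zamour \cite[\S4.5]{Zam}. In a quasi-Frobenius pair of odd type, take a translation outside the conjugates of the complement. Its connected centraliser is abelian and TI, and genericity forces this centraliser to have infinite index in its normaliser. Zamour uses this to classify quasi-Frobenius groups, and Alt\i nel, Corredor and Deloro \cite{ACD} refined the argument for the same purpose. We apply it to groups that are not assumed to have any TI subgroup. A minimal subgroup with a non-central $2$-torus is quasi-Frobenius modulo its centre; reductions of this kind appear in \cite{BB} and \cite{DW}. Once the two observations are combined, Theorem \ref{thm:field} has a short proof.

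Theorem \ref{thm:elliptic} needs more, because an element of a subgroup may be elliptic in $G$ without being elliptic in the subgroup. For example, every orientation-preserving isometry of Euclidean $3$-space commutes with a circle of rotations, and this fails in the Euclidean plane. We show that when ellipticity is lost in this way, the involutions of the minimal subgroup are the points of a plane with a reflection in every line, in the spirit of Bachmann \cite{Bac}. A rank computation shows that this plane contains a rectangle. From the rectangle we obtain a field with a definable complex conjugation, which cannot exist in a ranked structure.

\section{General preliminaries}

Our references for ranked groups are \cite{BN} and \cite{ABC}. Definable means interpretable with parameters. We write $\RM$ for the Morley rank, $d(X)$ for the smallest definable subgroup containing $X$, and $x^g=g^{-1}xg$. Degree means Morley degree. A \emph{four-group} is a copy of $(\mathbb{Z}/2\mathbb{Z})^2$.

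\subsection{Connectedness and generosity}

Suppose that a definable surjection $X\to Y$ has all its fibres of rank $f$. Then $\RM(X)=\RM(Y)+f$. If moreover $X$ has degree $1$, then so has $Y$, because a subset of $Y$ of full rank has a preimage of full rank. Connected groups have degree $1$, and in a connected group an element with finitely many conjugates is central.

\begin{fact}[\cite{BN}; \cite{BBC} for (5)]\label{f:basic}
Let $G$ be a ranked group.
\begin{enumerate}
\item If $G$ is infinite, it has an infinite definable connected abelian subgroup.
\item If $G$ is connected, a definable involutive automorphism with finitely many fixed points inverts $G$, and $G$ is then abelian.
\item If $G$ is connected and $Z(G)$ is finite, then $G/Z(G)$ has trivial centre.
\item If $G$ is abelian without involutions, it is uniquely $2$-divisible. If $N$ is a definable normal subgroup of any ranked group $G$, every $2$-element of $G/N$ lifts to a $2$-element of $G$.
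\item If $G$ is connected and non-trivial, every element has an infinite centraliser.
\item If $A$ is an infinite definable TI subgroup of finite index in its normaliser, then $\bigcup_{g\in G}A^g$ has the same rank as $G$.
\end{enumerate}
\end{fact}

The next result comes from the projective geometry of involutions. A proof through Bachmann's theorem is given in \cite[\S2]{Zam}.

\begin{fact}[{\cite[Theorem A]{DW}}]\label{f:DW}
Let $C<G$ be a quasi-Frobenius pair, where $G$ is a connected ranked group of odd type and $C$ is definable and connected. Then some translation of $G$ lies outside $\bigcup_{g\in G}C^g$.
\end{fact}

\subsection{Sylow theory}

\begin{fact}\label{f:sylow}
Let $G$ be a ranked $\Up$ group and let $T$ be a $2$-torus of $G$.
\begin{enumerate}
\item \cite[Corollary 6.22 and Theorem 10.11]{BN} The Sylow $2$-subgroups of $G$ are conjugate. Each is a finite extension of a maximal $2$-torus of $G$, isomorphic to $\mathbb{Z}(2^{\infty})^n$ for an integer $n$, the \emph{Prüfer rank} of $G$.
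\item \cite{PW} The Sylow $2$-subgroups of a definable quotient of $G$ are the images of those of $G$. So the quotient is $\Up$, and its maximal $2$-tori are the images of those of $G$.
\item \cite[Theorem 6.16]{BN} The group $N_G(T)/C_G(T)$ is finite.
\item \cite[Theorem 1]{AB} If $G$ is connected, so is $C_G(T)$.
\item \cite[Theorem 3]{BC} If $G$ is connected, every $2$-element lies in a $2$-torus.
\end{enumerate}
\end{fact}

We refer to (5) as \emph{torality}. It shows that the $2$-elements of a connected $\Up$ group are elliptic. By (1), if $x$ is elliptic in $G$, then every maximal $2$-torus of $C_G(x)$ is maximal in $G$. Recall also that the only automorphisms of finite order of $\mathbb{Z}(2^{\infty})$ are the identity and inversion.

\begin{lemma}\label{l:tori}
Let $G$ be a ranked $\Up$ group.
\begin{enumerate}
\item A finite $2$-subgroup $E$ normalising a definable subgroup $L$ normalises a maximal $2$-torus of $L$.
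\item If $G$ is connected and $T$ is a maximal $2$-torus, every $2$-element of $C_G(T)$ lies in $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take a Sylow $2$-subgroup of $LE$ containing $E$. Its maximal $2$-torus is normalised by $E$, and lies in $L$ by divisibility. For (2), apply torality in the connected group $C_G(T)$, whose only maximal $2$-torus is $T$.
\end{proof}

\subsection{Fields and simple groups}

A definable abelian group $U$ acted on by $S$ is \emph{$S$-minimal} if it is infinite and has no proper infinite definable $S$-invariant subgroup.

\begin{fact}\label{f:field}
In a ranked structure the following hold.
\begin{enumerate}
\item \cite[Theorem 9.1]{BN} Let $S$ be an infinite definable abelian group acting definably and faithfully on an $S$-minimal abelian group $U$. Then the ring of endomorphisms of $U$ generated by $S$ is a definable field $K$, and $U$ is definably a one-dimensional $K$-vector space.
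\item \cite[Theorem 8.1]{BN} An infinite definable field is algebraically closed.
\item \cite[Corollary 9.10]{BN} A connected solvable non-nilpotent definable group interprets an algebraically closed field.
\end{enumerate}
\end{fact}

In particular, \emph{an infinite definable field has no definable automorphism of order $2$}. Indeed, the fixed field would be infinite and definable, and would have a quadratic extension.

The next fact is used only for Theorem \ref{thm:nilpotent} and Corollary \ref{c:BB}.

\begin{fact}\label{f:simple}
\begin{enumerate}
\item \cite{ABC} An infinite simple ranked group which is not $\Up$ is an algebraic group over an algebraically closed field of characteristic $2$.
\item \cite[Chapter 7]{BN} A ranked group has a largest solvable normal subgroup and a largest nilpotent normal subgroup, and both are definable. A connected ranked group with no non-trivial abelian normal subgroup has a normal subgroup $Q$, with trivial centraliser, which is a direct product of finitely many definable infinite simple groups.
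\end{enumerate}
\end{fact}

\subsection{Midpoints}

The following lemma is classical. It says that the involutions form a \emph{symétron} in the sense of Poizat \cite{Poi}; see also \cite{CT}.

\begin{lemma}\label{l:midpoint}
Let $L$ be a ranked group containing no four-group, and let $P$ be its set of involutions.
\begin{enumerate}
\item For $p,q\in P$ there is a unique $m\in P$ with $p^m=q$. We call it the \emph{midpoint} of $p$ and $q$.
\item Let $\alpha$ be an automorphism of $L$ with $\alpha^2=1$ which fixes exactly one element $p$ of $P$. Then $q^{\alpha}=q^{p}$ for all $q\in P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $p$ and $q$ invert $d(pq)$. An involution of $d(pq)$ would commute with both, so it would equal both, and then $d(pq)=1$. Hence $d(pq)$ has no involution, and $pq$ has a square root $y$ in $d(pq)$. The element $m=py$ is an involution, and $pp^m=(pm)^2=pq$. Conversely, if $m\in P$ and $p^m=q$, then $pm$ and $y$ are square roots of $pq$ in $d(pm)$. This group is abelian without involutions, so $pm=y$.

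For (2), the midpoint of $q$ and $q^{\alpha}$ is fixed by $\alpha$, so it is $p$.
\end{proof}

We shall also need a known lemma of Alt\i nel (see \cite{ABC}), which follows quickly.

\begin{lemma}\label{l:altinel}
In a ranked structure, let $E$ be a definable connected elementary abelian $2$-group acting definably on a definable group $Q$ without involutions. Then the action is trivial.
\end{lemma}
\begin{proof}
Suppose not. By the descending chain condition, we may assume that $E$ centralises every proper definable $E$-invariant subgroup of $Q$. After factoring out the kernel, we may also assume that $E$ is infinite and faithful. Then $C_Q(f)=C_Q(E)$ for all $1\neq f\in E$.

Fix $1\neq e\in E$. The group $Q\rtimes\langle e\rangle$ contains no four-group, and its set of involutions is $P=\{eq: q\in Q,\ q^e=q^{-1}\}$. If $1\neq f\in E$ fixes $eq\in P$, then $e$ centralises and inverts $q$, so $q=1$. By Lemma \ref{l:midpoint}(2), all non-trivial elements of $E$ act on $P$ in the same way. As $e$ is a product of two of them, it acts trivially on $P$. So $P=\{e\}$ and $e$ centralises $Q$, a contradiction.
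\end{proof}

\section{Quasi-Frobenius sections and fields}

\subsection{Critical groups}

\begin{definition}
A connected ranked $\Up$ group $H$ is \emph{critical} if it has a non-central $2$-torus, while every proper definable connected subgroup centralises its own $2$-tori.
\end{definition}

A connected ranked $\Up$ group with a non-central $2$-element has a non-central $2$-torus, by torality. It therefore has a definable critical subgroup: take a definable connected subgroup of least rank with a non-central $2$-torus.

\begin{lemma}[compare with {\cite[Theorem 3.8]{BB}} and {\cite[Theorem B]{DW}}]\label{l:critical}
Let $H$ be critical, let $T$ be a maximal $2$-torus, and write $\overline{H}=H/Z(H)$.
\begin{enumerate}
\item The group $H$ has more than one maximal $2$-torus, and $H=d(T_1\cup T_2)$ for any two distinct ones.
\item The image $\overline{T}$ is a non-trivial maximal $2$-torus of $\overline{H}$, and $C_{\overline{H}}(\overline{T})<\overline{H}$ is a quasi-Frobenius pair.
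\item Some translation of $\overline{H}$ is not elliptic in $\overline{H}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $T$ were the only maximal $2$-torus, it would be normal, hence central by Fact \ref{f:sylow}(3), and all $2$-tori would be central. So there are several, and by conjugacy none is central. The group $d(T_1\cup T_2)$ is connected, since its connected component contains the divisible groups $T_1$ and $T_2$. If it were proper, $T_1$ and $T_2$ would commute and $T_1T_2$ would be a larger $2$-torus. This proves (1).

Let $C=C_H(T)$, a proper connected subgroup containing $Z(H)$. Its only maximal $2$-torus is $T$, so $N_H(C)=N_H(T)$ and $N_H(C)/C$ is finite. If $C^h\neq C$, then $T^h\neq T$, and $C\cap C^h=Z(H)$ by (1). Thus $\overline{C}<\overline{H}$ is quasi-Frobenius. The group $C_{\overline{H}}(\overline{T})$ is connected and contains $\overline{C}$. It normalises $\overline{C}$, because $\overline{C}$ is TI and $1\neq\overline{T}\leq\overline{C}$. So it equals $\overline{C}$. This proves (2), and (3) follows from Fact \ref{f:DW}.
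\end{proof}

\subsection{In search of a non-nilpotent Borel subgroup}

The next lemma is Zamour's argument \cite[\S4.5]{Zam}, with the refinement given by the Key Lemma of \cite{ACD}. We include a proof in the form we need. Nothing is assumed about the internal structure of $C$.

\begin{lemma}\label{l:zamour}
Let $G$ be a connected ranked group of odd type, let $T$ be a maximal $2$-torus, and let $C=C_G(T)$. Suppose that $C<G$ is quasi-Frobenius. Then $G$ has infinite definable connected abelian subgroups $A$ and $S$ such that $S$ normalises $A$ and $C_A(s)$ is finite for all $1\neq s\in S$.
\end{lemma}
\begin{proof}
An elliptic element $y\neq 1$ lies in a unique conjugate $C_y$ of $C$. Any element centralising or inverting $y$ normalises $C_y$, and so $C_G(y)^{\circ}\leq C_y$. By Fact \ref{f:DW} there are involutions $a,b$ such that $x=ab$ is not elliptic. Let $A=C_G(x)^{\circ}$, which is infinite by Fact \ref{f:basic}(5).

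We have $C_a\neq C_b$, since $x$ is not elliptic. Both $a$ and $b$ normalise $A$, and $C_A(a)^{\circ}=C_A(b)^{\circ}\leq C_a\cap C_b=1$. So $A$ is abelian and inverted by $a$ and $b$. This applies to any two involutions whose product is not elliptic.

Suppose that some $1\neq y\in A$ is elliptic. Then $A\leq C_y$, and $a$ and $b$ normalise $C_y$. They do not both lie in it; say $a\notin C_y$. Then $C_{C_y}(a)^{\circ}\leq C_y\cap C_a=1$, so $C_y$ is abelian and inverted by $a$. If $b\in C_y$, then $b$ centralises and inverts the infinite group $A$, contrary to $\Up$. So $b\notin C_y$, and $b$ also inverts $C_y$. Now $x$ centralises $C_y$, which contains a maximal $2$-torus, a contradiction.

Let $1\neq y\in A$. It is not elliptic, and $y=a(ay)=b(by)$ are factorisations into two involutions. Hence $a$ and $b$ invert $C_G(y)^{\circ}$, and $x$ centralises it. This gives $C_G(y)^{\circ}=A$. It follows that $A$ is TI.

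The conjugates of $C$ cover a generic subset of $G$, and they meet the conjugates of $A$ trivially. By Fact \ref{f:basic}(6) and connectedness, $N=N_G(A)^{\circ}$ is therefore strictly larger than $A$. By the previous paragraph $N$ is not abelian. Since $a$ normalises $N$, the group $C_N(a)$ is infinite by Fact \ref{f:basic}(2). Let $S$ be an infinite definable connected abelian subgroup of $C_N(a)$. Then $S\leq C_a$, and for $1\neq s\in S$ we get $C_A(s)^{\circ}\leq A\cap C_a=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
Let $H\leq G$ be critical, $Z=Z(H)$ and $\overline{H}=H/Z$. By Lemma \ref{l:critical}, we may apply Lemma \ref{l:zamour} to $\overline{H}$. We obtain subgroups $\overline{A}$ and $\overline{S}$. Choose an $\overline{S}$-minimal subgroup $\overline{V}\leq\overline{A}$. The action of $\overline{S}$ on it is faithful. By Fact \ref{f:field} we may identify $\overline{V}$ with $K^{+}$ and $\overline{S}$ with a subgroup of $K^{\times}$, where $K$ is a definable algebraically closed field generated as a ring by $\overline{S}$.

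It remains to lift this configuration to $H$. Let $V$ be the preimage of $\overline{V}$, and let $S$ be the connected component of the preimage of $\overline{S}$. Then $S$ is nilpotent and maps onto $\overline{S}$.

We claim that $V$ is abelian. Commutation induces a definable alternating bi-additive map $\beta:K\times K\to Z$. Its values are central in $H$, so
\[\beta(su,v)=\beta(u,s^{-1}v)\qquad(s\in\overline{S},\ u,v\in K).\]
The radical of $\beta$ is an $\overline{S}$-invariant additive subgroup, hence an ideal of $K$. Suppose that it is zero. Consider the elements $k\in K$ for which some $k^{*}\in K$ satisfies $\beta(ku,v)=\beta(u,k^{*}v)$ for all $u,v$. They form a subring containing $\overline{S}$, which is therefore $K$. The element $k^*$ is unique, and $k\mapsto k^{*}$ is a definable ring endomorphism inverting the infinite group $\overline{S}$. So it is an automorphism of order $2$, which is impossible. This proves the claim.

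Fix $s\in S\setminus Z$ and let $\varphi(v)=v^{-1}v^s$ for $v\in V$. This endomorphism of $V$ kills $Z$. It commutes with the action of $S$, which factors through the abelian group $\overline{S}$. On $V/Z$ it induces multiplication by $\overline{s}-1$, a bijection. Hence $U=\varphi(V)$ is $S$-invariant and maps isomorphically onto $\overline{V}$.

Finally, $US$ is definable, connected and solvable. It is not nilpotent because $[U,s]=U$. Any Borel subgroup containing it is non-nilpotent.
\end{proof}

\subsection{Groups with nilpotent Borel subgroups}

\begin{proof}[Proof of Theorem \ref{thm:nilpotent}]
The hypothesis says that every definable connected solvable subgroup is nilpotent. It passes to definable subgroups. It also passes to quotients by definable solvable normal subgroups, as one sees by taking connected components of preimages. Let $R$ be the solvable radical of $G$. Then $R^{\circ}$ is nilpotent, so $R^{\circ}=F(G)^{\circ}$.

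Let $\overline{G}=G/R$, and let $Q\trianglelefteq\overline{G}$ be given by Fact \ref{f:simple}(2). The simple factors of $Q$ have nilpotent Borel subgroups, so they are not algebraic groups over algebraically closed fields. They are therefore $\Up$ by Fact \ref{f:simple}(1), and have no involutions by Theorem \ref{thm:field}. Thus $Q$ has no involutions.

Suppose that $\overline{G}$ has an infinite elementary abelian $2$-subgroup. The connected component of its definable hull is non-trivial and centralises $Q$ by Lemma \ref{l:altinel}. This contradicts $C_{\overline{G}}(Q)=1$. So $\overline{G}$ is $\Up$. Its centre is trivial, so Theorem \ref{thm:field} shows that it has no involutions.

The $2$-elements of the connected group $G/R^{\circ}$ thus lie in the finite group $R/R^{\circ}$. By torality they are trivial. This proves the first assertion.

If $G$ is infinite and simple, then $F(G)=1$. So if $G$ has an involution, it has a non-nilpotent Borel subgroup, and Fact \ref{f:field}(3) provides a field.
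\end{proof}

\section{Elliptic translations}

This section proves Theorem \ref{thm:elliptic}. We first exclude a geometric configuration. We then treat Prüfer rank one, and finally reduce to that case.

\subsection{Planes with a reflection in every line}

\begin{proposition}\label{p:plane}
There is no ranked $\Up$ group $\Gamma$ with the following properties, where $P$ denotes the set of involutions of $\Gamma^{\circ}$.
\begin{enumerate}
\item[(a)] The set $P$ has more than one element, and $\Gamma^{\circ}$ contains no four-group.
\item[(b)] Each $a\in P$ lies in a unique $2$-torus $T_a$, and $C_{\Gamma}(T_a)\cap C_{\Gamma}(T_b)=1$ for $a\neq b$ in $P$.
\item[(c)] For $a\neq b$ in $P$, some element of $\Gamma$ inverts both $T_a$ and $T_b$.
\end{enumerate}
\end{proposition}

Conditions (a)--(c) hold in the full isometry groups of the real Euclidean and hyperbolic planes. There $P$ is the set of half-turns, and the element in (c) is the reflection in the line through $a$ and $b$.

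\textit{Throughout this subsection, $\Gamma$ is a ranked $\Up$ group satisfying (a), (b) and (c). We call the elements of $P$ points, and let $\Gamma$ act on them by conjugation.}

By (a), each $T_a$ is isomorphic to $\mathbb{Z}(2^{\infty})$. An element of $\Gamma$ fixing $a$ normalises $T_a$, so it centralises or inverts $T_a$ by Fact \ref{f:sylow}(3). By Lemma \ref{l:midpoint}, the set $P$ is a conjugacy class of $\Gamma^{\circ}$. It is therefore infinite and of degree $1$.

\begin{lemma}\label{l:B}
Let $a\neq b$ be points and let $B=C_{\Gamma^{\circ}}(ab)$.
\begin{enumerate}
\item No non-trivial element of $\Gamma^{\circ}$ fixes both $a$ and $b$.
\item The group $B$ is infinite, abelian, without involutions, and inverted by $a$. Moreover, $B=C_{\Gamma^{\circ}}(u)$ for all $1\neq u\in B$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $g\in\Gamma^{\circ}$ fixes $a$ and $b$, then $g^2$ centralises $T_a$ and $T_b$, so $g^2=1$. By (a), no involution of $\Gamma^{\circ}$ commutes with two points. This proves (1).

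The group $B$ is infinite by Fact \ref{f:basic}(5). It is normalised by $a$ and does not contain $a$. By Lemma \ref{l:midpoint}, all involutions of $B\langle a\rangle$ are conjugate to $a$ in that group, so none lies in $B$. Let $y\in B$, and let $m\in aB$ be the midpoint of $a$ and $a^y$. Then $y(am)^{-1}\in B$ centralises $a$ and $ab$, so it is trivial by (1). Hence $y=am$ is inverted by $a$, and $B$ is abelian.

If $1\neq u\in B$, then $au$ is a point different from $a$. By what we have just proved, $C_{\Gamma^{\circ}}(u)$ is abelian. It contains $B$, and in particular $ab$, so it equals $B$.
\end{proof}

By (b), the element given by (c) is unique and has order $2$.

\begin{nota}
For $a\neq b$ in $P$, let $w_{ab}$ be the involution inverting $T_a$ and $T_b$. We call these involutions \emph{lines}, and write $\Lambda$ for the set of lines. For $w\in\Lambda$, let $P_w$ be the set of points fixed by $w$. For $a\in P$, let $\Lambda_a$ be the set of lines fixing $a$.
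\end{nota}

The map $(a,b)\mapsto w_{ab}$ is definable. Indeed, inverting $T_a$ is the same as inverting $d(T_a)$, and the groups $d(T_a)$ are conjugate to each other.

\begin{lemma}\label{l:lines}
Let $w$ be a line.
\begin{enumerate}
\item The line $w$ inverts $T_c$ for every $c\in P_w$. In particular, two distinct points are fixed by exactly one line.
\item For $c\in P_w$, the element $wc$ is a line fixing $c$. The sets $P_{wc}$, for $c\in P_w$, partition $P$.
\item We have $\RM(P)=2\RM(P_w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $w=w_{ab}$ and let $c\in P_w$. The midpoint of $a$ and $c$ commutes with $w$, by uniqueness, and conjugates $T_a$ to $T_c$. This proves (1).

If $t\in T_c$ has order $4$, then $w^t=wt^2=wc$. So $wc$ is a line fixing $c$, and $\RM(P_{wc})=\RM(P_w)$. Send each point $p$ to the midpoint of $p$ and $p^w$, which lies in $P_w$. The fibre of this definable map over $c$ is $\{p:p^w=p^c\}=P_{wc}$. This proves (2) and (3).
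\end{proof}

One should think of $wc$ as the perpendicular to $w$ at $c$. The next lemma produces a rectangle, and so rules out hyperbolic behaviour.

\begin{lemma}\label{l:rectangle}
There are points $a\neq b$ such that each of the two lines $w_{ab}$ and $w_{ab}a$ centralises a non-trivial element of $C_{\Gamma^{\circ}}(ab)$.
\end{lemma}
\begin{proof}
Write $\RM(P)=2r$. Then $r>0$, and every $P_w$ has rank $r$. The set $X$ of ordered pairs of distinct points has rank $4r$ and degree $1$. The map $(a,b)\mapsto w_{ab}$ from $X$ onto $\Lambda$ has fibres of rank $2r$. So $\Lambda$ has rank $2r$ and degree $1$. In the same way, the map $b\mapsto w_{ab}$ shows that $\RM(\Lambda_a)=r$.

Two distinct lines have at most one common point. The pairs of distinct lines with a common point therefore form a set of rank $\RM(P)+2\RM(\Lambda_a)=4r$. Since $\Lambda^2$ has rank $4r$ and degree $1$, the pairs of lines with no common point form a set of rank less than $4r$.

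By Lemma \ref{l:lines}(2), the definable map
\[X\longrightarrow\Lambda^2,\qquad (a,b)\longmapsto(w_{ab}a,\ w_{ab}b)\]
takes its values in this smaller set. So it is not injective. Take $(a,b)\neq(a',b')$ with the same image, and put $w=w_{ab}$ and $w'=w_{a'b'}$. Then
\[ab=(wa)(wb)=(w'a')(w'b')=a'b'.\]
In particular $a\neq a'$. Both $a$ and $a'$ invert $ab$, so $1\neq aa'\in C_{\Gamma^{\circ}}(ab)$. The line $wa=w'a'$ fixes $a$ and $a'$, so it centralises $aa'$. The line $w$ centralises $ab$.
\end{proof}

\textit{We fix such a pair $(a,b)$ and put $B=C_{\Gamma^{\circ}}(ab)$.}

\begin{lemma}\label{l:rotation}
The torus $T_a$ normalises $B$.
\end{lemma}
\begin{proof}
Let $W=\{v\in\Lambda_a: C_B(v)\neq 1\}$. For $1\neq u\in B$, a line $v\in\Lambda_a$ centralises $u$ if and only if it fixes the point $au$, that is, $v=w_{a,au}$. So the subgroups $C_B(v)$, for $v\in W$, cover $B$ and meet pairwise trivially. By Lemma \ref{l:rectangle} there are at least two of them, so all are proper. A group is never the union of two proper subgroups, so $|W|\geq 3$.

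By Lemma \ref{l:B}(2), each $v\in W$ normalises $B$. As $B$ is abelian, uniquely $2$-divisible and inverted by $a$, we have
\[B=C_B(v)\times C_B(va).\]
The second factor is non-trivial, so $va\in W$. Thus $Wa=W$.

Put $n=\RM(B)>0$ and $f(v)=\RM(C_B(v))$. Then $f(v)+f(va)=n$, and $f(v)+f(v')\leq n$ for distinct $v,v'\in W$. Given $v\in W$, choose $v'\in W\setminus\{v,va\}$. Both $v'$ and $v'a$ differ from $v$, and $f$ is at least $n/2$ on one of them. Hence $f(v)\leq n/2$. The same holds for $va$, so $f(v)=n/2$ for every $v\in W$.

It follows that the definable map $u\mapsto w_{a,au}$ from $B^{\circ}\setminus\{1\}$ to $W$ is onto, with all fibres of rank $n/2$. So $W$ has degree $1$.

Let $R=C_{\Gamma}(a)\cap N_{\Gamma}(B)$. This definable group contains $W$ and $a$. Since $W$ has degree $1$, exactly one coset of $R^{\circ}$ meets $W$ in a set of rank $\RM(W)$. Multiplication by $a$ preserves $W$, so it preserves this coset. Hence $a\in R^{\circ}$. By torality $a$ lies in a $2$-torus of $R^{\circ}$, and by (b) this torus is $T_a$.
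\end{proof}

\begin{proof}[Proof of Proposition \ref{p:plane}]
Let $\Theta=d(T_a)$, an infinite definable abelian subgroup of $\Gamma^{\circ}$ normalising $B$. An element of $\Theta$ centralising some $1\neq u\in B$ fixes $a$ and $au$, so it is trivial by Lemma \ref{l:B}(1). Thus $\Theta$ acts freely on $B\setminus\{1\}$.

Let $U\leq B$ be $\Theta$-minimal, let $1\neq u\in U$, and let $v=w_{a,au}$. The involution $v$ inverts $\Theta$ and centralises $u$. So $U\cap U^v$ is a definable $\Theta$-invariant subgroup containing the infinite orbit of $u$. By minimality, $v$ normalises $U$.

By Fact \ref{f:field}(1), the group $\Theta$ generates a definable infinite field of endomorphisms of $U$. Conjugation by $v$ is a definable automorphism of this field. It inverts $\Theta$, so it has order $2$. This is impossible.
\end{proof}

\subsection{The case of Prüfer rank one}

\begin{proposition}\label{p:rankone}
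Let $G$ be a connected ranked $\Up$ group of Prüfer rank one with more than one involution. Then some translation of $G$ is not elliptic.
\end{proposition}

\textit{Throughout this subsection, $G$ is a counterexample.} All non-trivial $2$-tori of $G$ are then maximal. By Lemma \ref{l:tori}(2), a $2$-element normalising one of them either lies in it or inverts it.

\begin{lemma}\label{l:dihedral}
\begin{enumerate}
\item Any two distinct involutions invert a common maximal $2$-torus.
\item Every Sylow $2$-subgroup has the form $T\rtimes\langle w\rangle$, where $T$ is a maximal $2$-torus and $w$ is an involution inverting $T$. In particular, a $2$-element of order at least $4$ lies in every maximal $2$-torus that it normalises.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a\neq b$ be involutions and $x=ab$. Since $x$ is elliptic, Lemma \ref{l:tori}(1) gives a maximal $2$-torus $T\leq C_G(x)$ of $G$ normalised by $a$. Suppose that $a\in T$. Then $a$ centralises and inverts $x$, so $x$ is an involution centralising $T$. Hence $x\in T$ and $x=a$, which is absurd. So $a$ inverts $T$, and so does $b=ax$.

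In a Sylow $2$-subgroup containing $T\langle a\rangle$, the torus $T$ is normal and self-centralising, so it has index $2$. Thus $T\langle a\rangle$ is a Sylow $2$-subgroup, and its elements outside $T$ are involutions. Now (2) follows by conjugacy.
\end{proof}

\begin{lemma}\label{l:unique}
Every involution $k$ of $G$ lies in a unique $2$-torus.
\end{lemma}
\begin{proof}
Let $M=C_G(k)^{\circ}$ and let $T$ be a $2$-torus containing $k$. All such tori lie in $M$ and are conjugate there. So it is enough to show that $T$ is central in $M$.

By Lemma \ref{l:tori}(2), every non-trivial $2$-torus of $M$ contains $k$. By torality, $k$ is then the only involution of $M$. By Lemma \ref{l:dihedral}(2), $T$ is a Sylow $2$-subgroup of $M$.

Suppose that $T$ is not central in $M$. Then $T_0=T\cap Z(M)$ is finite and contains $k$. Choose $t\in T\setminus T_0$ with $t^2\in T_0$. Its order is at least $4$. The group $\overline{M}=M/T_0$ has $T/T_0$ as a Sylow $2$-subgroup, so it contains no four-group. Its set of involutions $P$ is the conjugacy class of $\overline{t}$. This class is infinite, because $t$ is not central in $M$ and $T_0$ is finite.

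Let $w$ be an involution inverting $T$. It normalises $M$ and $T_0$, so it acts on $P$, and it fixes $\overline{t}$. If it fixes no other element of $P$, then Lemma \ref{l:midpoint}(2) shows that $wt$ fixes all of $P$. But $wt$ is also an involution inverting $T$. Replacing $w$ by $wt$ if necessary, we may therefore assume that $w$ fixes some $\overline{s}\neq\overline{t}$, with $s\in t^M$.

The finite $2$-group $\langle s,w\rangle T_0$ lies in a Sylow $2$-subgroup of $G$. The maximal $2$-torus of that subgroup contains $s$, since $s$ has order at least $4$. Its involution is therefore $k\in\langle s\rangle$. As $w\neq k$, the involution $w$ inverts $s$. Hence
\[x=t^{-1}s=(t^{-1}w)(ws)\]
is a translation, and so it is elliptic.

Since $t^2$ is central in $M$, we have $s^2=t^2$. Therefore $x^t=t^{-2}st=s^{-1}t=x^{-1}$. By Lemma \ref{l:tori}(1), the element $t$ normalises a maximal $2$-torus of $G$ contained in $C_G(x)$. By Lemma \ref{l:dihedral}(2) it lies in this torus, so it centralises $x$. Thus $x^2=1$. As $x\in M$, we get $x\in\langle k\rangle\leq T_0$. This contradicts $\overline{s}\neq\overline{t}$.
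\end{proof}

\begin{nota}
For an involution $k$, let $T_k$ be the $2$-torus containing it. Let $H$ be a definable critical subgroup of $G$, and let $Z=Z(H)$.
\end{nota}

The subgroup $H$ exists because $G$ has more than one maximal $2$-torus. By torality, the maximal $2$-tori of $H$ are the $T_a$ with $a$ an involution of $H$. There are at least two of them. An involution of $Z$ would lie in all of them, so $Z$ has no involution.

\begin{lemma}\label{l:perp}
Let $a\neq b$ be involutions of $H$. Then there is an involution $w\in N_G(H)$ which inverts $T_a$ and $T_b$, and such that $ab$ centralises $T_w$.
\end{lemma}
\begin{proof}
Let $w$ be the involution of a maximal $2$-torus inverted by $a$ and $b$. Then $ab$ centralises $T_w$. The involution $w$ commutes with $a$ and $b$, and differs from both. By Lemma \ref{l:unique} it normalises $T_a$ and $T_b$, so it inverts them. It therefore normalises $d(T_a\cup T_b)$, which is $H$ by Lemma \ref{l:critical}(1).
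\end{proof}

\begin{lemma}\label{l:nofour}
The group $H$ contains no four-group.
\end{lemma}
\begin{proof}
Suppose that $c\neq e$ are commuting involutions of $H$. Then $T_c\langle e\rangle\leq H$ is a Sylow $2$-subgroup of $G$. By conjugacy of Sylow $2$-subgroups in $N_G(H)$, every involution $w$ of $N_G(H)$ lies in $H$, and then $T_w\leq H$. By Lemma \ref{l:perp}, every translation of $H$ is elliptic in $H$.

Since $Z$ has no involution, the involutions of $H/Z$ lift to involutions of $H$ by Fact \ref{f:basic}(4). So every translation of $H/Z$ is elliptic. This contradicts Lemma \ref{l:critical}(3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rankone}]
Let $\Gamma=N_G(H)/C_G(H)$, a ranked $\Up$ group, and write bars for images in $\Gamma$. We check the three conditions of Proposition \ref{p:plane}.

We begin with an observation. If $n\in N_G(H)$ and $\overline{n}$ centralises $\overline{h}$, where $h$ is a $2$-element of $H$, then $n$ centralises $h$. Indeed, $h^n=hz$ with $z\in H\cap C_G(H)=Z$. The element $z$ is then a $2$-element, so $z=1$.

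By conjugacy, the maximal $2$-tori of $N_G(H)$ all lie in $H$. They meet $Z$ trivially. By Fact \ref{f:sylow}(2), the non-trivial $2$-tori of $\Gamma$ are therefore the groups $\overline{T_a}\simeq T_a$, with $a$ an involution of $H$. By torality, the involutions of $\Gamma^{\circ}$ are the corresponding elements $\overline{a}$.

If $a\neq b$ are involutions of $H$, they do not commute, by Lemma \ref{l:nofour}. By the observation, $\overline{a}$ and $\overline{b}$ do not commute either, and in particular they are distinct. This gives (a) and the first part of (b). If $\overline{n}$ centralises $\overline{T_a}$ and $\overline{T_b}$, the observation shows that $n$ centralises $d(T_a\cup T_b)=H$, so $\overline{n}=1$. This completes (b). Condition (c) follows from Lemma \ref{l:perp}. So $\Gamma$ contradicts Proposition \ref{p:plane}.
\end{proof}

\subsection{The general case}

We can now prove Theorem \ref{thm:elliptic}: if $i$ is a non-central involution of a connected ranked $\Up$ group $G$, then $ii^g$ is not elliptic for some $g\in G$.

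\textit{Until the end of the proof, $(G,i)$ is a counterexample with $\RM(G)$ minimal.} Note that $(G,j)$ is also a counterexample for every $j\in i^G$.

\begin{lemma}\label{l:centre}
We may assume that $Z(G)=1$.
\end{lemma}
\begin{proof}
Suppose that the image of $i$ is central in $G/Z(G)$. Then each $ii^g$ is central in $G$ and inverted by $i$, so it has square $1$. As $G$ is $\Up$, the centre has only finitely many such elements. So $i^G$ is finite and $i$ is central, a contradiction.

By Fact \ref{f:sylow}(2), elliptic elements have elliptic images. So $G/Z(G)$, with the image of $i$, is again a counterexample. By minimality $Z(G)$ is finite, and by Fact \ref{f:basic}(3) the quotient has trivial centre. We replace $G$ by this quotient.
\end{proof}

\begin{lemma}\label{l:sign}
If $j\in i^G$ normalises a maximal $2$-torus $T$, then $j$ centralises or inverts $T$.
\end{lemma}
\begin{proof}
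The group $S=\{tt^j:t\in T\}$ is a $2$-torus centralised by $j$. If $S=1$, then $j$ inverts $T$. Otherwise $L=C_G(S)$ is a proper definable connected subgroup containing $j$ and $T$.

Let $g\in L$ and $x=jj^g$. The torus $S$ lies in a maximal $2$-torus of $C_G(x)$. The latter is maximal in $G$, because $x$ is elliptic in $G$. It lies in $L$, because it is abelian and contains $S$. So $x$ is elliptic in $L$. By minimality $j$ is central in $L$, and therefore centralises $T$.
\end{proof}

\begin{lemma}\label{l:prufer}
The Prüfer rank of $G$ is one.
\end{lemma}
\begin{proof}
If $i$ commuted with all its conjugates, they would generate an elementary abelian $2$-group. This group would be finite, and $i$ would be central. So there is $g\in G$ such that $y=ii^g$ satisfies $y^2\neq 1$. By Lemma \ref{l:tori}(1), the involution $i$ normalises a maximal $2$-torus $T$ of $G$ contained in $C_G(y)$. It does not centralise $y$, so $i\notin T$. By Lemmas \ref{l:tori}(2) and \ref{l:sign}, it inverts $T$.

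Let $\Omega=\{z\in T:z^2=1\}$. Each $z\in\Omega$ commutes with $i$. Writing $z=t^2$ with $t\in T$, we get $iz=i^t\in i^G$.

The finite $2$-group $\Omega$ normalises $C_G(i)$, so it normalises a maximal $2$-torus $T_1$ of $G$ contained in $C_G(i)$. By Lemma \ref{l:tori}(2), $i\in T_1$. Lemma \ref{l:sign}, applied to $iz$, shows that every $z\in\Omega$ centralises or inverts $T_1$.

Suppose that $|\Omega|\geq 4$. Then some involution $z\in\Omega$ centralises $T_1$. The proper subgroup $L=C_G(z)^{\circ}$ contains $T$ and $T_1$. So it contains $i$, and $i$ is not central in $L$.

Let $h\in L$ and $x=ii^h$. If $x^2=1$, then $x$ is elliptic in $L$ by torality. Suppose that $x^2\neq 1$. The group $\langle i,z\rangle$ normalises $C_G(x)$, so it normalises a maximal $2$-torus $T_2$ of $G$ contained in $C_G(x)$. Both $i$ and $iz$ invert $x$, so neither lies in $T_2$. By Lemmas \ref{l:tori}(2) and \ref{l:sign}, both invert $T_2$. Hence $z$ centralises $T_2$, and $T_2\leq L$. So $x$ is elliptic in $L$ in this case too.

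Thus $(L,i)$ is a counterexample of smaller rank. This contradiction shows that $|\Omega|=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
By Lemma \ref{l:prufer}, torality, and the conjugacy of maximal $2$-tori, all involutions of $G$ are conjugate to $i$. So all translations of $G$ are elliptic. There is more than one involution, since $i$ is not central. This contradicts Proposition \ref{p:rankone}.
\end{proof}

\begin{corollary}\label{c:BB}
Conjecture \ref{conj:BB} holds.
\end{corollary}
\begin{proof}
If $G$ is $\Up$, apply Theorem \ref{thm:elliptic}. Otherwise, by Fact \ref{f:simple}(1), $G$ is a simple algebraic group in characteristic $2$ and $T$ is a maximal unipotent subgroup, so that $C_G(T)=Z(T)$. Then $G$ contains a copy of $\mathrm{SL}_2(\mathbb{F}_2)$. It therefore has a translation of order $3$, which lies in no conjugate of $Z(T)$.
\end{proof}

\begin{corollary}
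Let $G$ be a connected ranked $\Up$ group and let $T$ be a maximal $2$-torus. If $G=\bigcup_{g\in G}C_G(T)^g$, then $T$ is central.
\end{corollary}
\begin{proof}
By finiteness of the rank and Fact \ref{f:basic}(3), some term $Y$ of the upper central series of $G$ is such that $G/Y$ has trivial centre. Every element of $G/Y$ is elliptic, so $G/Y$ has no involution by Theorem \ref{thm:elliptic}. Hence $T\leq Y$. The nilpotent group $Y$ has a unique Sylow $2$-subgroup, so $T$ is normal in $G$. By Fact \ref{f:sylow}(3) it is central.
\end{proof}

We end with two limits of these results. They say nothing about simple groups without involutions. Also, we have not shown that the group of scalars in Theorem \ref{thm:field} can be chosen to contain $-1$, as it can in an algebraic group. In a critical group, this amounts to passing from a weakly standard Borel subgroup to a standard one, in the sense of \cite[\S4.5]{Zam}. Lemma \ref{l:rotation} takes such a step, but it relies on reflections supplied by the ambient group.

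\end{document}
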